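\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Irreducibility of Littlewood polynomials by counting modulo $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a random polynomial of degree $n=p^r-1$ with independent uniform
coefficients $\pm1$, where $p$ is $2$ or an odd prime for which $2$ is a
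primitive root modulo $p^2$. We give a short elementary proof that
\[
\PP(f\text{ is reducible})\ll n^{-1/2}.
\]
This recovers and sharpens a theorem of Bary-Soroker, Hokken, Kozma and Poonen.
In a separate final section, we combine the method with a known estimate for
divisors of low degree to obtain the bound $n^{-c}$ in every degree.
\end{abstract}

\maketitle

\section{Introduction}

A Littlewood polynomial is one whose coefficients all equal $1$ or $-1$.
Choose such a polynomial $f$ of degree $n$, giving equal weight to each.
It has long been expected (see \cite{BKK,BV,Konyagin,OP}) that
\begin{equation}\label{eq:con}
\lim_{n\to\infty}\PP(f\text{ is irreducible over }\Q)=1.
\end{equation}
By work of Breuillard and Varj\'u \cite{BV}, this follows from the Riemann
hypothesis for Dedekind zeta functions. With no hypothesis, Bary-Soroker,
Koukoulopoulos and Kozma \cite{BKK} bounded the probability away from $0$, and
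Kogler \cite{Kogler} recently settled the analogous problem for coefficients in
$\{0,1\}$. Bary-Soroker, Hokken, Kozma and Poonen established \eqref{eq:con}
along certain sequences of degrees:

\begin{theorem}[{\cite[Theorem~1.2]{BHKP}}]\label{thm:BHKP}
Let $n=p^r-1$ with $r\geq1$, where $p$ is $2$ or a prime $\geq7$ for which $2$
is a primitive root modulo $p^2$. Then, for an absolute constant $c>0$,
\[
\PP(f\textnormal{ is irreducible})\geq1-n^{-c}.
\]
\end{theorem}

Their proof distinguishes three ranges of $p$ and relies in each of them on the
analytic estimates of \cite{BKK}. It also uses Newton polygons and a numerical
verification. We give an elementary proof that needs none of these and handles
all $p$ together. It also admits $p=3$ and $p=5$, and gives an explicit
exponent. Call $n$ \emph{special} if $n=p^r-1$ with $r\geq1$, where $p$ is $2$
or any odd prime for which $2$ is a primitive root modulo $p^2$.

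\begin{theorem}\label{thm:main}
For special $n$, with an absolute implied constant,
\[
\PP(f\textnormal{ is reducible})\ll n^{-1/2}.
\]
\end{theorem}

\begin{remark}\label{rem:deduce}
Theorem~\ref{thm:main} implies Theorem~\ref{thm:BHKP}. Indeed, it gives the
exponent $c=1/3$ for all special $n$ beyond an absolute bound. In each of the
finitely many remaining degrees the probability of irreducibility is positive,
because $X^n-X^{n-1}-\dots-X-1$ is irreducible for every $n\geq1$
\cite{Brauer}. Decreasing $c$ therefore covers these degrees too.
\end{remark}

\begin{remark}
The exponent $1/2$ cannot be improved: for $n=2^r-1$, the probability that
$f(1)=0$ is $\gg n^{-1/2}$.
\end{remark}

The idea is that, in special degrees, a factorization $f=gh$ produces a second
Littlewood polynomial when the coefficients of $h$ are reversed. This rules out
one of the four choices modulo $4$ at each of about $\frac12\deg h$ pairs of
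coefficients of $g$ and $h$, so divisors of large degree are rare
(\S\ref{sec:large}). Divisors of small degree are few enough to be treated one
at a time (\S\ref{sec:small}).

Several ingredients come from earlier work. The factorization of $f$ modulo $2$,
and the use of the fact that $f$ is determined modulo $4$, are from \cite{BHKP}.
Reversing one factor is a device of Ljunggren \cite{Ljunggren}, developed by
Filaseta \cite{Filaseta}. The closest precedent for \S\ref{sec:large} is
\cite[Proposition~2.1]{Kogler}, where this device is combined with exposing
coefficients one at a time, also gaining a factor $3/4$ per step. That argument
draws on the randomness of the reduction modulo $2$, which a Littlewood
polynomial lacks. Our count takes place one binary digit higher, and needs no
separate treatment of self-reciprocal divisors. The plan of \S\ref{sec:small}
is that of Konyagin \cite{Konyagin}, with Dobrowolski's theorem replaced by a
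congruence of the kind used by Borwein, Dobrowolski and Mossinghoff \cite{BDM}.

The proof of Theorem~\ref{thm:main} ends in \S\ref{sec:proof}. The final section
is a supplement, on which that proof does not depend. There we show that the
same count, joined to one result of \cite{BKK}, gives \eqref{eq:con} in full.

\begin{theorem}\label{thm:all}
For an absolute constant $c>0$ and every $n\geq1$, we have
$\PP(f\textnormal{ is irreducible})\geq1-n^{-c}$.
\end{theorem}

To our knowledge this has not appeared before, although \cite{Kogler} announces
future work on more general coefficient distributions.

\section{Divisors modulo \texorpdfstring{$2$}{2}}
\label{sec:mod2}

Changing the sign of $f$ does not affect its reducibility, so from now on $f$
is uniform among the $2^n$ monic Littlewood polynomials of degree $n$. Write
$u_j$ for the coefficient of $X^j$ in a polynomial $u$, and $\bar u$ for the
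reduction of $u\in\Z[X]$ modulo $2$. If $u_0\neq0$, let
$u^*\coloneqq X^{\deg u}u(1/X)$ be its reversal. Then $(uv)^*=u^*v^*$ and
$u^{**}=u$. Whatever the signs in $f$, its reduction is
\[
F\coloneqq1+X+\dots+X^n\in\FF_2[X].
\]

\begin{lemma}\label{lem:mod2}
If $n$ is special, then $F$ has at most $n+1$ divisors. Each nonconstant
divisor $H$ satisfies $H^*=H$ and divides $X^q-1$ for some positive integer
$q\leq2\deg H$.
\end{lemma}

\begin{proof}
If $p=2$, then $F=(X+1)^n$, so $H=(X+1)^d$ for some $d$. Take $q$ to be the
power of $2$ in $[d,2d)$.

If $p$ is odd, then $F=\Phi_p\Phi_{p^2}\cdots\Phi_{p^r}$, where $\Phi_k$ is the
$k$th cyclotomic polynomial. A primitive root modulo $p^2$ is a primitive root
modulo every power of $p$, so these factors are irreducible over $\FF_2$. Hence
$H$ is one of the $2^r\leq n+1$ subproducts, each of which equals its reversal.
If $\Phi_q$ is the factor of $H$ of largest degree, then $H$ divides $X^q-1$
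and $q\leq2\varphi(q)\leq2\deg H$.
\end{proof}

\section{Divisors of large degree}
\label{sec:large}

\begin{lemma}\label{lem:large}
Let $H$ be a divisor of $F$ with $H^*=H$, of degree $d\in[1,n/2]$, and let
$m\coloneqq\lfloor(d-1)/2\rfloor$. Then
\[
\PP(f\textnormal{ has a monic divisor $h\in\Z[X]$ with }\bar h=H)\leq(3/4)^m.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a count modulo $4$.}
Put $G\coloneqq F/H$. A \emph{lift} is a pair $(g,h)$ of monic polynomials in
$\Z[X]$ with $\bar g=G$ and $\bar h=H$. Call it \emph{admissible} if $gh$ is a
Littlewood polynomial. A lift has $n$ nonleading coefficients, each of
prescribed parity, so the lifts fall into $2^n$ classes modulo $4$. Since
$1\not\equiv-1\pmod4$, the class of an admissible lift determines $gh$. As $f$
takes $2^n$ equally likely values, the probability in question is at most the
proportion of classes that contain an admissible lift.

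\smallskip
\emph{Step 2: a second Littlewood polynomial.}
For an admissible lift, write $f=gh$ and $w\coloneqq gh^*$. Then
$f^*=g^*h^*$ and $w^*=g^*h$, so
\begin{equation}\label{eq:twin}
ww^*=ff^*.
\end{equation}
The coefficient of $X^n$ in this identity gives
\begin{equation}\label{eq:norm}
w_0^2+w_1^2+\dots+w_n^2=n+1.
\end{equation}
Every $w_j$ is odd, because $\bar w=GH^*=F$. Hence every $w_j$ is $\pm1$.

\smallskip
\emph{Step 3: at most three options out of four.}
Fix the residues modulo $4$ of all coefficients other than $g_1,\dots,g_m$ and
$h_1,\dots,h_m$. Since $2m<\deg h\leq\deg g$, this fixes the residues of
$g^*_j$ and $h^*_j$ for all $j\leq m$. Now choose the residues of $(g_k,h_k)$
for $k=1,\dots,m$ in turn. There are four options at each step. It suffices to
show that, whatever the earlier choices, at most three of them extend to an
admissible lift.

Suppose that all four options at step $k$ extend, and take one admissible lift
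for each. The coefficients $f_j,w_j,w^*_j$ with $j<k$, and $f^*_j$ with
$j\leq k$, are determined modulo $4$ by the earlier choices. Being $\pm1$, they
are the same for the four lifts. Comparing coefficients of $X^k$ in
\eqref{eq:twin}, we find that
\[
\sigma\coloneqq f_0^*f_k-w_0^*w_k-w_0w_k^*
\]
is also the same for the four lifts. On the other hand,
\[
f_k\equiv h_0g_k+g_0h_k+A,\qquad
w_k\equiv g_k+B,\qquad
w_k^*\equiv h_k+C\pmod4,
\]
where $A,B,C$ depend only on the earlier choices, and $g_0,h_0$ are odd. So
each of $f_k,w_k,w_k^*$ equals $1$ for two of the four lifts and $-1$ for the
other two. Summing over the four lifts gives $4\sigma=0$. This is impossible,
since $\sigma$ is a sum of three odd numbers.
\end{proof}

\section{Divisors of small degree}
\label{sec:small}

\begin{lemma}\label{lem:root}
Let $n$ be special, and let $h\in\Z[X]$ be monic of degree $d\geq1$ with
$\bar h\mid F$. Then there are a complex root $\alpha$ of $h$ and a positive
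integer $t\leq4d$ such that $\alpha^t=1$ or $|\alpha^t|\geq3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mod2}, we have $X^q=1+2v+hu$ for some positive $q\leq2d$ and
some $u,v\in\Z[X]$. Put $t\coloneqq2q$. Squaring shows that every root $\alpha$
of $h$ satisfies
\[
\alpha^t-1=4\bigl(v(\alpha)+v(\alpha)^2\bigr).
\]
The product of $v(\alpha)+v(\alpha)^2$ over the $d$ roots is an integer, so one
of its factors is $0$ or has absolute value at least $1$.
\end{proof}

\begin{lemma}\label{lem:small}
For special $n$, the probability that $f$ has a monic divisor in $\Z[X]$ with
degree in $[1,n^{1/4}]$ is $O(n^{-1/2})$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. A nonzero polynomial with coefficients in
$\{0,\pm1\}$ has no root of absolute value $\geq2$, since its leading term
dominates there. So a monic divisor of $f$ of degree $d$ has coefficients of
absolute value at most $3^d$. Hence only $\exp(O(n^{1/2}))$ polynomials $h$ of
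degree in $[1,n^{1/4}]$ can occur as monic divisors of $f$. For each of them,
fix $\alpha$ and $t\leq4n^{1/4}$ as in Lemma~\ref{lem:root}.

Suppose first that $|\alpha^t|\geq3$. Let $s\coloneqq\lfloor n/t\rfloor$, and
condition on all coefficients of $f$ except $f_0,f_t,\dots,f_{(s-1)t}$. At most
one choice of these $s$ signs gives $f(\alpha)=0$: subtracting two such choices
would make $\alpha^t$ a root of a nonzero polynomial with coefficients in
$\{0,\pm1\}$. Thus $\PP(h\mid f)\leq2^{-s}$, and all such $h$ together
contribute at most
\[
\exp(O(n^{1/2}))\cdot2^{1-n^{3/4}/4}\ll n^{-1/2}.
\]

If one of the remaining $h$ divides $f$, then $f$ vanishes at a root of unity
of some order $k\leq4n^{1/4}$, and hence at its conjugate
$\zeta\coloneqq\exp(2\pi i/k)$. Write $f(\zeta)=\sum_{a=0}^{k-1}S_a\zeta^a$,
where $S_a$ is the sum of the $f_j$ with $j\equiv a\pmod k$. The $S_a$ are
independent. Each contains at least $\lfloor n/k\rfloor$ random signs, so it
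takes any given value with probability $O(\sqrt{k/n})$. The equation
$f(\zeta)=0$ determines $S_0$ in terms of the other sums. For $k\geq3$ it
determines both $S_0$ and $S_1$ in terms of the others, because
$\zeta\notin\R$. The total contribution is therefore
\[
\ll n^{-1/2}+\sum_{3\leq k\leq4n^{1/4}}\frac kn\ll n^{-1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

If $f$ is reducible, then by Gauss's lemma it has a monic divisor $h\in\Z[X]$
of degree $d\in[1,n/2]$. Lemma~\ref{lem:small} covers $d\leq n^{1/4}$. For
larger $d$, Lemma~\ref{lem:mod2} leaves at most $n+1$ possibilities for
$\bar h$, and Lemma~\ref{lem:large} applies to each of them. Therefore
\[
\PP(f\text{ is reducible})\ll n^{-1/2}+(n+1)(3/4)^{n^{1/4}/2-1}\ll n^{-1/2}.
\]
This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:BHKP}.\qed

\section{Supplement: proof of Theorem~\ref{thm:all}}
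\label{sec:all}

Now let $n$ be arbitrary. As in Remark~\ref{rem:deduce}, we may assume that it
is large. In place of \S\ref{sec:small} we use \cite[Corollary~1(a)]{BKK}:
\emph{there are $\theta,c>0$ such that, for large $n$, the probability that $f$
has an irreducible factor of degree less than $\theta n$ is at most $n^{-c}$.}

At most $2\sqrt n$ distinct irreducible factors of $F$ have degree
$\leq\frac12\log_2n$, and the other factors have total multiplicity at most
$2n/\log_2n$. So $F$ has at most $(n+1)^{2\sqrt n}\,2^{2n/\log_2n}=\exp(o(n))$
divisors. Fix a factorization $F=GH$ with $d\coloneqq\deg H\in[\theta n,n/2]$,
and keep the notation of \S\ref{sec:large}. Step~1 and the identities
\eqref{eq:twin} and \eqref{eq:norm} do not require $H^*=H$. It therefore
suffices to show that the proportion of classes containing an admissible lift
is $O(\exp(-\delta n))$, with $\delta>0$ depending only on $\theta$.

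Let $Z$ be the set of $j\in\{0,\dots,n\}$ with $(GH^*)_j=0$, and put
$z\coloneqq\#Z$. Note that $0,n\notin Z$. For an admissible lift, $w_j$ is even
exactly when $j\in Z$, and \eqref{eq:norm} becomes
\begin{equation}\label{eq:budget}
\sum_{j\in Z}w_j^2+\sum_{j\notin Z}(w_j^2-1)=z,
\end{equation}
with all terms nonnegative. Let $\epsilon\in(0,1/2)$ be a constant to be chosen
in terms of $\theta$.

\smallskip
\emph{Case 1: $z\geq\epsilon n$.}
By \eqref{eq:budget}, an admissible lift has $w_j\equiv2\pmod4$ for at most
$z/4$ indices $j$. Pick one of the $2^n$ classes uniformly at random, condition
on $h\bmod4$, and form $w=gh^*\bmod4$. For $j<d\leq\deg g$, the residue $w_j$
is $g_j$ plus a function of the $g_i$ with $i<j$. For $d\leq j<n$, it is
$h_0g_{j-d}$ plus a function of the $g_i$ with $i>j-d$. So within each of these
two ranges, the $w_j$ are independent and uniform on the two residues allowed
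by their parity. The number of $j$ with $w_j\equiv2\pmod4$ is thus $Y_1+Y_2$,
where $Y_1$ and $Y_2$ are binomial variables with success probability $1/2$ and
with $z$ trials between them. If $Y_1+Y_2\leq z/4$, then one of the two is at
least $z/8$ below its mean. By Hoeffding's inequality, this has probability at
most $2\exp(-z/32)\leq2\exp(-\epsilon n/32)$.

\smallskip
\emph{Case 2: $z<\epsilon n$.}
For an admissible lift, let $v$ be obtained from $w$ by deleting the terms with
coefficient $\pm1$. Then $\sum_j|v_j|\leq z$ by \eqref{eq:budget}. Splitting
each $v_j$ into its positive and negative parts, we see that there are at most
$\binom{2n+2+z}{z}\leq\exp(O(\epsilon\log(1/\epsilon)n))$ possibilities for $v$.

Consider only the admissible lifts with a given $v$. The set
$E\coloneqq Z\cup\{j:v_j\neq0\}$ has at most $2z$ elements. We have $w_j=v_j$
for $j\in E$ and $w_j=\pm1$ for $j\notin E$, so each $w_j$ is still determined
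by its residue modulo $4$. Step~3 uses only this fact and the values
$w_k,w_k^*\in\{\pm1\}$, so it applies at every $k\leq m$ with $k\notin E$ and
$n-k\notin E$. At most $2z$ values of $k$ are lost, and $m\geq\theta n/2-1$.
Summing over $v$, we find that the proportion of classes containing an
admissible lift is at most
\[
\exp\bigl(O(\epsilon\log(1/\epsilon)n)\bigr)\cdot
(3/4)^{\theta n/2-1-2\epsilon n}.
\]
This is exponentially small in $n$ once $\epsilon$ is small enough in terms of
$\theta$.\qed

\end{document}
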